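# KPZ universality for the nonlinear stochastic heat equation, and its sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ solve $\partial_tu=\frac12\partial_x^2u+\sigma(u)\xi$ on $\mathbb R$, where $\xi$ is space-time white noise and $\sigma$ is a fixed Lipschitz function, regular at $0$, with $\sigma(0)=0\ne\sigma'(0)$. For compactly supported data, we prove that $\log u$ converges under KPZ scaling to the directed landscape, whatever $\sigma$ does away from $0$. For flat data and $\sigma(z)\asymp\min(z,z^\gamma)$, there is a phase transition. If $\gamma>5/6$, the limit is the KPZ fixed point. If $1/2<\gamma\le5/6$, the fluctuations have exact order $t^{2-2\gamma}$ and a power-law tail. We also treat reaction terms under a sharp dissipativity condition, and we compute the moment Lyapunov exponents when $\sigma$ is asymptotically linear.

## 1. Introduction

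We study

$$\partial_tu=\tfrac12\partial_x^2u+b(u)+\sigma(u)\xi,\qquad x\in\mathbb R,\quad u(0)=u_0\ge0, \tag{1}$$

where $\sigma$ and $b$ are globally Lipschitz and vanish at $0$. Write $Z_f$ for the solution of the linear equation ($b=0$, $\sigma(z)=z$) started from $f$ and driven by the same noise. Write $p_t$ and $P_t$ for the heat kernel and semigroup of $\frac12\partial_x^2$.

### Previous results

The linear equation is exactly solvable. Amir, Corwin and Quastel [ACQ] proved that $\log Z$ has Tracy–Widom fluctuations of order $t^{1/3}$. Quastel–Sarkar [QS], Virág [V] and Wu [W] proved convergence to the KPZ fixed point [MQR], and Wu proved convergence to the directed landscape [DOV]. The moment Lyapunov exponents are $k(k^2-1)/24$ [Ch, DT, GL].

Much less was known for nonlinear $\sigma$.

* On $\mathbb R$, when $\inf|\sigma(z)/z|>0$, the best decay estimates we know of are upper bounds $\exp(-ct^{1/3})$. They hold for the total mass [CCKK] and, locally, for flat data [KKM1]. They do not identify the leading order of $\log u$.
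* On a torus, Khoshnevisan, Kim and Mueller [KKM2] coupled (1) to its linearization at large times. The fluctuations there are Gaussian. They ask for a parallel theory on $\mathbb R$, with the directed landscape as the limit.
* The moment comparison of Joseph, Khoshnevisan and Mueller [JKM] bounds the Lyapunov exponents in terms of $\inf\sigma(z)/z$ and $\sup\sigma(z)/z$. The two bounds agree only for linear $\sigma$. Their second open problem asks whether some exponent of integer order $k\ge2$ exists when $\sigma(z)/z\to\lambda$ at infinity.

### New results

Our basic hypothesis is that, for some $\kappa>0$ and $\mu\in\mathbb R$,

$$\sigma(z)=z+O(z^{1+\kappa}),\qquad b(z)=\mu z+O(z^{1+\kappa})\qquad(z\downarrow0). \tag{H}$$

We may take $\kappa\le1/4$. The slope $1$ is only a normalization: if $\sigma'(0+)=\beta\neq0$, consider $u(\beta^{-4}t,\beta^{-2}x)$. We write $X_t=O_P(a_t)$ if $\lim_{K\to\infty}\limsup_{t\to\infty}\mathbb P(|X_t|>Ka_t)=0$.

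**Theorem 1 (localized data).** *Assume (H) and $b=0$. Let $u_0$ be bounded and compactly supported, with $\int u_0>0$. Then the family*

$$\log\frac{u(t,x)}{Z_{u_0}(t,x)},\qquad \log\frac{\int u(t,y)\,dy}{\int Z_{u_0}(t,y)\,dy}\qquad(t\ge1,\ x\in\mathbb R)$$

*is tight.*

For extended data we allow $u_0$ and $x$ to depend on $t$. We assume that, for a fixed $A$,

$$0\le u_0\le1,\qquad P_tu_0(x)\ge\exp(-At^{1/3}). \tag{I}$$

The main example is $u_0\equiv1$.

**Theorem 2 (extended data).** *Assume (H) and (I).*

*(a) If $|\sigma(z)|\ge c_0z$ for $z\geq 0$, with $c_0>0$, and $\sup_{z>0}b(z)/z<c_0^4/24$, then*
$$\log u(t,x)=\mu t+\log Z_{u_0}(t,x)+O_P(\log t).$$

*(b) If $b=0$ and $|\sigma(z)|\ge c_0\min(z,z^\gamma)$ for $z\geq0$, with $c_0>0$ and $\gamma\in(5/6,1)$, then for some $\varepsilon>0$,*
$$\log u(t,x)=\log Z_{u_0}(t,x)+O_P(t^{1/3-\varepsilon}).$$

The constant $1/24$ in (a) cannot be increased. Take $\sigma(z)=z$, $b(z)=\mu\min(z,1)$ with $\mu>1/24$, and $u_0\equiv1$. Then $\mathbb Eu(t,0)\le1+\mu t$, whereas $\mu t+\log Z_1(t,0)$ grows linearly.

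Let $\mathcal L$ be the directed landscape. For a solution started at time $Ts$, put

$$\mathfrak h_T(t,x)=2^{1/3}T^{-1/3}\Big[\log u(Tt,2^{1/3}T^{2/3}x)+\big(\tfrac1{24}-\mu\big)T(t-s)\Big].$$

**Corollary 3 (KPZ universality).** *The following limits hold as $T\to\infty$, in finite-dimensional distributions.*

*(i) In the setting of Theorem 1, start a solution at time $Ts$ from $u_0(\cdot-2^{1/3}T^{2/3}y)$ for each $(s,y)$, all with the same noise. Then $\mathfrak h_T(t,x)\to\mathcal L(s,y;t,x)$ as a four-parameter field. Moreover, for the solution started from $u_0$ at time $0$,*

$$\frac{\log u(T,0)+T/24}{(T/2)^{1/3}}\Rightarrow \mathrm{TW}_{\rm GUE},\qquad \frac{\log\int u(T,y)\,dy+T/24}{T^{1/3}/2}\Rightarrow\mathrm{TW}_{\rm GOE}.$$

*(ii) Let $\sigma,b$ be as in Theorem 2(a) or (b), and let $\mathfrak f\le0$ be continuous. Start at time $0$ from $\exp\{2^{-1/3}T^{1/3}\mathfrak f(2^{-1/3}T^{-2/3}\,\cdot)\}$. Then $\mathfrak h_T(t,x)$ converges to the KPZ fixed point $\sup_y[\mathfrak f(y)+\mathcal L(0,y;t,x)]$. In particular, $u_0\equiv1$ gives GOE Tracy–Widom fluctuations.*

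The exponent $5/6$ is sharp.

**Theorem 4 (breakdown of universality).** *Assume (H), $b=0$ and $u_0\equiv1$. Suppose that $c_0\min(z,z^\gamma)\le|\sigma(z)|\le C_0z^\gamma$ for $z\ge0$, with $c_0>0$ and $\gamma\in(1/2,5/6]$. Put*

$$\theta=\frac1{4(1-\gamma)},\qquad U_t=\frac{\log u(t,0)+t/24}{t^{2-2\gamma}}.$$

*Then $U_t=O_P(1)$, and there are $c,C>0$ such that for all $r\ge1$,*

$$cr^{-\theta}\le\liminf_{t\to\infty}\mathbb P(U_t>r)\le\limsup_{t\to\infty}\mathbb P(U_t>r)\le Cr^{-\theta}.$$

Every subsequential limit of $U_t$ is therefore nondegenerate and has a power-law tail. By convergence of types, no centering and scaling gives a Tracy–Widom limit. We do not prove that $U_t$ has a unique limit law.

Typical behavior is governed by the slope of $\sigma$ at $0$. The moments are governed by its slope at infinity.

**Theorem 5 (Lyapunov exponents).** *Let $b=0$ and $u_0\equiv1$. Suppose that $\sigma(z)/z\to\lambda>0$ as $z\to\infty$ and that $\sigma$ has no zero in $[1,\infty)$. Hypothesis (H) is not needed. Then for every real $k\ge1$,*

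$$\lim_{t\to\infty}\frac1t\log\mathbb E\,u(t,x)^k=\frac{\lambda^4k(k^2-1)}{24}.$$

If $\sigma$ has a zero in $[1,\infty)$, then $u$ is bounded and the limit is $0$. So Theorem 5 settles the problem of [JKM] for the Laplacian and $\sigma(0)=0$. Corollary 3 answers the question of [KKM2] under (H).

### Method

We replace the linear dynamics by the nonlinear dynamics one time step at a time, as in Lindeberg's method. Lemma 7 shows that a step causes a small *relative* error wherever $u$ has little mass. The problem is then to find when the mass dies out.

For $\sigma(z)\asymp\min(z,z^\gamma)$, clusters of mass that survive until time $\tau$ have density of order $\tau^{-\theta-1/2}$. Heuristically, such a cluster at distance $L$ raises $\log u(t,0)$ by $\tau/24-L^2/2t$. Balancing the two terms at $L=\tau^{\theta+1/2}$ gives $\tau=t^{2-2\gamma}$, which reaches $t^{1/3}$ at $\gamma=5/6$.

The use of fractional moments to prove decay comes from the theory of directed polymers [CSY] and from [CCKK].

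## 2. Cited facts

We write $\|\cdot\|_k$ for the $L^k(\Omega)$ norm, $m(f)=\int f$, and $m_t=m(u(t))$. Constants $c,C>0$ may change from line to line. Call $f\ge0$ *admissible* if $0<\int e^{-|y|}f(y)\,dy<\infty$.

**(F1)** [Mu, Sh, CD, CK] For admissible data, (1) has a unique mild solution. It is Markov, strictly positive for $t>0$, and monotone in $u_0$ and in $b$. If $b=0$, then $\mathbb Eu(t)=P_tu_0$. If also $m(u_0)<\infty$, then $m_t$ is a continuous martingale with quadratic variation $\int_0^t\!\int\sigma(u)^2$.

**(F2)** [AJRS] The linear equation has a positive continuous Green's function $Z(s,y;t,x)$. It depends only on the noise in $[s,t]$, satisfies the Chapman–Kolmogorov identity, and is invariant in law under translations and time reversal. The ratio
$$\hat Z(s,y;t,x)=Z(s,y;t,x)/p_{t-s}(x-y)$$
has mean one and is stationary in $y$. Its one-point law depends only on $t-s$, and we let $\hat Z_{t-s}$ have this law. The positive moments of $\hat Z_t$ are locally bounded in $t\geq0$. By the lower-tail bound of [CG1], $\sup_{1/2\le h\le1}\mathbb E\hat Z_h^{-2}<\infty$.

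**(F3)** We have $\log\hat Z_t=-t/24+O_P(t^{1/3})$ [ACQ]. For every real $k>0$, $t^{-1}\log\mathbb E\hat Z_t^k\to(k^3-k)/24$ [DT]. By [CG2, Theorem 1.4], and Markov's inequality when $s\le1$,

$$\mathbb P\big(\log Z_1(s,0)+s/24\ge wt^{1/3}\big)\le Ce^{-cw}\qquad(0\le s\le t,\ t\ge1,\ w\ge0). \tag{2}$$

**(F4)** [W] Under the scaling of Corollary 3, $\log Z(s,y;t,x)$ converges in law to $\mathcal L$. For the data in Corollary 3(ii), $\log Z_{u_0}$ converges in law to the KPZ fixed point. Both convergences are locally uniform. Also $\mathcal L(0,0;1,0)\sim\mathrm{TW}_{\rm GUE}$ and $\sup_y\mathcal L(0,y;1,0)\sim2^{-2/3}\mathrm{TW}_{\rm GOE}$ [DOV, J].

We record one consequence. Uniformly in admissible $f$ and in $x$,

$$\log Z_f(t,x)\ge\log P_tf(x)-t/24-O_P(t^{1/3}). \tag{3}$$

Indeed, $Z_f(t,x)/P_tf(x)=\int\hat Z(0,y;t,x)\,\pi(dy)$ for a deterministic probability measure $\pi$. Suppose $\mathbb P(\hat Z_t<w)\le\eta$. By Markov's inequality, $\pi\{y:\hat Z<w\}\le1/2$ with probability at least $1-2\eta$, and then the integral is at least $w/2$.

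## 3. The replacement estimate

**Lemma 6.** *Let $k\ge2$ and $h\le1$, and let $u$ start from an admissible $f$. Then $\|u(h,x)\|_k\le CP_hf(x)$. Moreover,*

$$\|u(h,x)-e^{\mu h}Z_f(h,x)\|_k\le CP_hg(x)$$

*in each of the following cases.*

*(A) (H) holds, $f=f_1+f_2$ with $f_i\ge0$ and $m(f_1)<\infty$, and $g=m(f_1)^\kappa f_1+f_2$.*

*(B) $b=0$, $\mu=0$, $|\sigma(z)-z|\le\varepsilon z+C_\varepsilon$ for $z\ge0$, and $g=\varepsilon f+C_\varepsilon$.*

*The constant $C$ depends only on $k,\sigma,b$.*

*Proof.* The Brownian bridge identity writes $p_{h-s}(x-z)p_s(z-y)$ as $p_h(x-y)$ times a Gaussian density in $z$ of variance $s(h-s)/h$. By Minkowski's inequality, for $g\geq0$,

$$\int p_{h-s}(x-z)^2\,P_sg(z)^2\,dz\le\sqrt{\frac{h}{s(h-s)}}\;P_hg(x)^2 .$$

Let $\mathcal KF(h)=\int_0^h\sqrt{h/(s(h-s))}\,F(s)\,ds$. Suppose predictable fields $\Phi,\Psi$ satisfy $\|\Phi(s,z)\|_k+\|\Psi(s,z)\|_k\le\sqrt{F(s)}\,P_sg(z)$. The Burkholder–Davis–Gundy (BDG) and Minkowski inequalities give

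$$\Big\|\int_0^h\!\!\int p_{h-s}(x-z)\big(\Phi\,\xi(ds\,dz)+\Psi\,dz\,ds\big)\Big\|_k^2\le C\,P_hg(x)^2\,\mathcal KF(h). \tag{4}$$

The operator $\mathcal K$ maps $s^{j/2}$ to $\mathrm B(\frac{j+1}2,\frac12)h^{(j+1)/2}$, and these Beta factors tend to $0$. Hence $\sum_jC^j\mathcal K^j1$ is bounded on $[0,1]$ for every $C$. Applying (4) with $g=f$ to the Picard iterates proves the first claim.

The difference $D=u-e^{\mu s}Z_f$ equals the integral in (4) with
$$\Phi=D+(\sigma(u)-u),\qquad \Psi=\mu D+(b(u)-\mu u).$$
In case (A), both remainders are at most $C\min(u,u^{1+\kappa})$ in absolute value. By the first claim, their $L^k$ norms are at most

$$C\min\big(P_sf,(P_sf)^{1+\kappa}\big)\le C\big[(P_sf_1)^{1+\kappa}+P_sf_2\big]\le Cs^{-\kappa/2}P_sg,$$

where we used $P_sf_1\le m(f_1)s^{-1/2}$. In case (B), their norms are at most $CP_sg$.

The function $F(h)=\sup_x\|D(h,x)\|_k^2/P_hg(x)^2$ is bounded, because $f$ is a.e. at most a multiple of $g$. Since $\kappa<1/2$, (4) gives $F\le C+C\mathcal KF$. Iterating gives $F\le C$. ∎

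Fix $t\ge1$ and $x$. Put $J=\lceil t\rceil$, $h=t/J\in[\frac12,1]$ and $t_n=nh$. Define

$$G_n(y)=e^{-\mu t_n}Z(t_n,y;t,x)\quad(n<J),\qquad G_J=e^{-\mu t}\delta_x,\qquad M_n=\langle u(t_n),G_n\rangle.$$

Thus $M_0=Z_{u_0}(t,x)$ and $M_J=e^{-\mu t}u(t,x)$. Everything in this section also holds with $\delta_x$ replaced by Lebesgue measure when $b=0$ and $m(u_0)<\infty$.

Let $\mathcal H_n$ be generated by the noise outside $[t_n,t_{n+1}]$. Both $u(t_n)$ and $G_{n+1}$ are $\mathcal H_n$-measurable. By Chapman–Kolmogorov, $M_{n+1}-M_n=\langle D_n,G_{n+1}\rangle$, where $D_n$ is the difference in Lemma 6 for the initial datum $f=u(t_n)$ at time $t_n$. Let $g_n$ be the corresponding function $g$. Lemma 6 and Minkowski's inequality give, for every $k\ge1$,

$$\mathbb E\big[|M_{n+1}-M_n|^k\,\big|\,\mathcal H_n\big]^{1/k}\le C\langle P_hg_n,G_{n+1}\rangle\le C\,\mathbb E\big[\langle g_n,G_n\rangle\,\big|\,\mathcal H_n\big]. \tag{5}$$

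**Lemma 7.** *Assume (H). For deterministic intervals $I_n$, possibly empty or equal to $\mathbb R$, put*

$$\nu_n=\int_{I_n}u(t_n,y)\,dy,\qquad \mathcal E_n=\int_{I_n^c}u(t_n,y)G_n(y)\,dy,$$

*and assume $\nu_n<\infty$ a.s. There are random variables $R_n\ge0$ with $\mathbb ER_n\le C(\sigma,b)$ such that*

$$|M_{n+1}-M_n|\le R_n(\nu_n^\kappa M_n+\mathcal E_n)\qquad(0\le n<J).$$

*Proof.* Use case (A) with $f_1=u(t_n)1_{I_n}$. Let $X=\langle g_n,G_n\rangle$, so that $X\le\nu_n^\kappa M_n+\mathcal E_n$. Define $R_n=|M_{n+1}-M_n|/X$.

The ratio $X/\mathbb E[X|\mathcal H_n]$ is an average of $\hat Z(t_n,y;t_{n+1},y')$ against an $\mathcal H_n$-measurable probability measure in $(y,y')$. By Jensen's inequality and (F2), $\mathbb E[X^{-2}|\mathcal H_n]\le C\,\mathbb E[X|\mathcal H_n]^{-2}$. Now apply Cauchy–Schwarz and (5) with $k=2$. ∎

From now on $\delta=t^{-2/\kappa}$. With probability at least $1-C/t$ we have $\sum_nR_n\le t^2/2$. On that event, iterating Lemma 7 shows that

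$$\max_{n_0\le n<J}\nu_n\le\delta\quad\Longrightarrow\quad\tfrac12M_{n_0}-t^2\mathcal E\le M_J\le2M_{n_0}+t^2\mathcal E, \tag{6}$$

where $\mathcal E=\sum_{n_0\le n<J}\mathcal E_n$. Taking $I_n=\emptyset$ instead gives $M_{n+1}\le(1+R_n)M_n$, and therefore

$$\log M_{n_0}\le\log M_0+O_P(n_0). \tag{7}$$

## 4. Proof of Theorem 1

The next lemma follows the scheme of [CCKK], but needs no lower bound on $\sigma$ away from $0$.

**Lemma 8.** *In the setting of Theorem 1, almost surely $m_s\le\exp(-s^{1/4})$ for all large $s$.*

*Proof.* Fix $K$; constants may depend on it. First start the equation from any $f$ with $0<m:=m(f)\le K$. Put $\Delta=m_1-m$ and $v=\int(P_1f)^2\le m^2$. We claim that

$$\mathbb E\Delta^2\ge cv,\qquad\mathbb E\Delta^4\le Cv^2. \tag{8}$$

By BDG and Lemma 6, $\|\Delta\|_4^2\le C\int_0^1\langle f,P_{2s}f\rangle\,ds$. This is at most $Cv$, because $p_{2s}\le s^{-1/2}p_2$.

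For the lower bound, Itô's isometry gives
$$\int_0^1\!\!\int\mathbb E(u-P_sf)^2\le\int_0^1\!\!\int\mathbb E\sigma(u)^2=\mathbb E\Delta^2.$$
As $\sigma$ is Lipschitz, it follows that $\int_0^1\!\int\sigma(P_sf)^2\le C\,\mathbb E\Delta^2$. Choose $z_0>0$ with $\sigma(z)\ge z/2$ on $[0,z_0]$. For $s\in[\frac12,1]$, the function $w=P_sf$ is $K$-Lipschitz and vanishes at infinity.

* If $\sup w\le z_0$, then $\int\sigma(w)^2\ge\frac14\int w^2\ge v/4$.
* Otherwise $w\in[z_0/2,z_0]$ on an interval of length at least $z_0/(2K)$, so $\int\sigma(w)^2\ge c\ge cv/K^2$.

This proves (8).

Let $\zeta=\Delta/m\ge-1$. We have $\sqrt{1+\zeta}\le1+\frac\zeta2-\frac{\zeta^2}{4(2+\zeta)}$. By Cauchy–Schwarz and (8),
$$\mathbb E\frac{\zeta^2}{2+\zeta}\ge\frac{(\mathbb E\zeta^2)^2}{\mathbb E[\zeta^2(2+\zeta)]}\ge\frac{cv}{m^2}.$$
Hence $\mathbb E\sqrt{m_1}\le\sqrt m-cv\,m^{-3/2}$. With $m'=\int_{|y|>\ell}P_1f$ we have $v\ge(m-m')^2/(2\ell)$, so for $\ell\ge1$,

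$$\mathbb E\sqrt{m_1}\le(1-c/\ell)\sqrt m+C\sqrt{m'}.$$

Apply this at time $n$ with $f=u(n)$ and $\ell=n^{2/3}$. Since $u_0$ has compact support, $\mathbb Em'\le Ce^{-cn^{1/3}}$. Let $A_n=\{m_0,\dots,m_n\le K\}$ and $y_n=\mathbb E[\sqrt{m_n};A_n]$. Then
$$y_{n+1}\le(1-cn^{-2/3})y_n+Ce^{-cn^{1/3}}.$$
Iterating from $\lceil n/2\rceil$ to $n$ gives $y_n\le Ce^{-cn^{1/3}}$.

By the maximal inequality for the supermartingale $\sqrt{m_s}$, the probabilities $\mathbb P(A_n,\ \sup_{s\ge n}m_s>e^{-(n+1)^{1/4}})$ are summable. This proves the lemma on $\{\sup_sm_s\le K\}$. Since $\sup_sm_s<\infty$ a.s., we may let $K\to\infty$. ∎

*Proof of Theorem 1.* For $\varepsilon\in(0,1]$, let $u^\varepsilon\le u$ start from $\varepsilon u_0$, and let $m^\varepsilon_s$ be its mass. Put $\Gamma_\varepsilon=\sup_s(1+s)^2(m^\varepsilon_s)^\kappa$. Then

$$\Gamma_\varepsilon\le\big(\sup_sm_s^\varepsilon\big)^{\kappa/2}\,\sup_s(1+s)^2m_s^{\kappa/2}.$$

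By Lemma 8 and the maximal inequality, $\Gamma_1<\infty$ a.s. and $\Gamma_\varepsilon\to0$ in probability as $\varepsilon\to0$.

Apply Lemma 7 to $u^\varepsilon$ with $I_n=\mathbb R$, and put $\Xi_\varepsilon=\sum_nR_n(1+t_n)^{-2}$. Then $\mathbb E\,\Xi_\varepsilon\le C$ uniformly in $\varepsilon,t,x$, and $\sum_n|M_{n+1}/M_n-1|\le\Gamma_\varepsilon\Xi_\varepsilon$. Consequently

$$\varepsilon(1-\Gamma_\varepsilon\Xi_\varepsilon)\le\frac{u(t,x)}{Z_{u_0}(t,x)}\le e^{\Gamma_1\Xi_1}.$$

Tightness follows on taking $\varepsilon$ small. Using Lebesgue measure in place of $\delta_x$ gives the statement about total mass. ∎

## 5. Proof of Theorem 2(a)

**Lemma 9.** *Under the hypotheses of Theorem 2(a), there is $\alpha\in(0,1)$ such that whenever $0\le u_0\le\varepsilon$,*

$$\mathbb E\Big(\int_j^{j+1}u(s,y)\,dy\Big)^\alpha\le C\varepsilon^\alpha e^{-cs}\qquad(s\ge0,\ j\in\mathbb Z).$$

*Proof.* Let $Q=\sup_{z>0}b(z)/z$. Choose $\alpha$ with $Q<c_0^4(1-\alpha^2)/24$. By (F1) and stationarity, we may assume that $b(z)=Qz$, $u_0\equiv\varepsilon$ and $j=0$. Then $w=e^{-Qs}u$ satisfies
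$$w(s,x)=\varepsilon+\int_0^s\!\!\int p_{s-r}(x-y)\Phi(r,y)\,\xi(dr\,dy),\qquad |\Phi|\ge c_0w>0.$$

Put $q=c_0w/\Phi$ and $\eta=q\xi+\sqrt{1-q^2}\,\xi'$, where $\xi'$ is an independent white noise. By Lévy's characterization, $\eta$ is a white noise. Let $V$ solve $\partial_sV=\frac12\partial_x^2V+c_0V\eta$ with $V(0)\equiv\varepsilon$.

For any square-integrable predictable $\Psi$,

$$\mathbb E\Big[w(s,x)\int\Psi\,d\eta\Big]=c_0\int_0^s\!\!\int p_{s-r}(x-y)\,\mathbb E[w(r,y)\Psi(r,y)]\,dy\,dr,$$

and $V$ satisfies the same identity. By induction on the order, $w$ and $V$ have the same inner product with every iterated Wiener integral of $\eta$. Thus $\mathbb E[w\,|\,\eta]=V$, and Jensen's inequality gives
$$\mathbb E\Big(\int_0^1w(s,x)\,dx\Big)^\alpha\le\mathbb E\Big(\int_0^1V(s,x)\,dx\Big)^\alpha.$$

The field $V$ has the law of $\varepsilon Z_1(c_0^4s,c_0^2x)$, and $c_0\le1$ by (H). It therefore suffices to prove

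$$\mathbb E\Big(\int_0^1Z_1(s,x)\,dx\Big)^\alpha\le C\exp\{(\alpha^3-\alpha)s/24+o(s)\}. \tag{9}$$

Let $X_i=\int_0^1\!\int_i^{i+1}Z(0,y;s,x)\,dy\,dx$. With the noise extended to negative times,
$$Z(-1,i;s+1,0)\ge X_i\cdot\min_{y\in[i,i+1]}Z(-1,i;0,y)\cdot\min_{x\in[0,1]}Z(s,x;s+1,0).$$
The three factors are independent. The last two are positive, with laws that do not depend on $i$ or $s$. Hence $\mathbb EX_i^\alpha\le Cp_{s+2}(i)^\alpha\,\mathbb E\hat Z_{s+2}^\alpha$. Summing over $i$ and using (F3) gives (9). ∎

*Proof of Theorem 2(a).* Translate so that $x=0$, and take $I_n=[-t^2,t^2]$. For any initial datum bounded by $1$ we have $\mathbb Eu(s,y)\le e^{Qs}$, so $\mathbb E\mathcal E\le e^{Ct-t^3/2}$. By (3) and (I), $t^K\mathcal E/Z_{u_0}(t,0)\to0$ in probability for every $K$.

For data bounded by $\varepsilon$, Lemma 9 gives
$$\mathbb P\Big(\max_{n_0\le n<J}\nu_n>\delta\Big)\le Ct^3\delta^{-\alpha}\varepsilon^\alpha e^{-cn_0}.$$
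For large $K$, this tends to $0$ in each of the following two cases.

* Take $\varepsilon=1$ and $n_0=\lceil K\log t\rceil$. Then (6) and (7) give the upper bound.
* Take the solution started from $t^{-K}u_0$, which lies below $u$, and $n_0=0$. Then (6) gives $e^{-\mu t}u(t,0)\ge\frac14t^{-K}Z_{u_0}(t,0)$ with probability tending to one. ∎

## 6. A sharp extinction estimate

In this section $b=0$ and $|\sigma(z)|\ge c_0\min(z,z^\gamma)$ with $\gamma\in(1/2,1)$. Put

$$\theta=\frac1{4(1-\gamma)},\qquad a=\theta+\frac12,\qquad\Sigma_\ell(f)=\sum_{j\in\mathbb Z}\Big(\int_{j\ell}^{(j+1)\ell}f\Big)^{1/2}.$$

Note that $\sqrt{m(f)}\le\Sigma_{2\ell}(f)\le\Sigma_\ell(f)\le\sqrt2\,\Sigma_{2\ell}(f)$.

**Lemma 10.** *There are $\ell_0,C$ such that for all $\ell\ge\ell_0$, $s\ge0$ and $u_0$ with $\Sigma_\ell(u_0)<\infty$,*

$$\mathbb E\,\Sigma_\ell(u(s))\le Ce^{-s/\ell^2}\Sigma_\ell(u_0)+C\ell^{-a}m(u_0).$$

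*Proof.* Let $\phi(x)=\ell^{-1}\operatorname{sech}(x/\ell)$, $Y=\phi*u(s)$ and $S_s=\int\sqrt Y\,dx$. Since $e^{-|x|}\le\operatorname{sech}x\le2e^{-|x|}$, subadditivity of the square root gives

$$c\sqrt\ell\,\Sigma_\ell(u(s))\le S_s\le C\sqrt\ell\,\Sigma_\ell(u(s)). \tag{10}$$

Also $\phi''\le\ell^{-2}\phi$ and $|\phi'|\le\ell^{-1}\phi$. Therefore

$$Y''\le\ell^{-2}Y,\qquad e^{-|x-y|/\ell}\le Y(x)/Y(y)\le e^{|x-y|/\ell}. \tag{11}$$

By Jensen's inequality, $\mathbb ES_s\le e^{s/(4\ell^2)}S_0<\infty$.

For fixed $x$, $Y(x)$ is a positive semimartingale with drift $\frac12Y''(x)$ and quadratic variation rate $\int\phi(x-y)^2\sigma(u(y))^2dy$. Apply Itô's formula to $e^{s/\ell^2}\sqrt{Y(x)}$, localize, use Fatou's lemma, and integrate in $x$. This gives

$$e^{s/\ell^2}\mathbb ES_s+\int_0^se^{r/\ell^2}\mathbb E\mathcal D_r\,dr\le S_0+\frac5{4\ell^2}\int_0^se^{r/\ell^2}\mathbb ES_r\,dr, \tag{12}$$

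where, by (11),

$$\mathcal D=\frac18\iint Y(x)^{-3/2}\phi(x-y)^2\sigma(u(y))^2\,dy\,dx\ge\frac1{14\ell}\int\sigma(u)^2Y^{-3/2}.$$

We bound the last integral from below. By (11) again,

$$S=\int u(y)\int\phi(x-y)Y(x)^{-1/2}\,dx\,dy\le8\int uY^{-1/2}.$$

Let $H\ge1$ and $\mathcal A=\{u\ge Y/16,\ Y\le H\}$. Removing the sets $\{u<Y/16\}$ and $\{Y>H\}$ gives
$$\int_{\mathcal A}uY^{-1/2}\ge S/16-H^{-1/2}m(u).$$
The function $\min(z,z^{2\gamma-1})$ is nondecreasing, so $\sigma(u)^2\ge c_0^2\,u\,(Y/16)H^{2\gamma-2}$ on $\mathcal A$. Hence, for some $c_1=c_1(c_0)>0$,

$$\mathcal D\ge c_1\ell^{-1}H^{2\gamma-2}\big(S-16H^{-1/2}m(u)\big).$$

Take $\ell_0=5/(4c_1)$ and $H=(\ell/\ell_0)^{2\theta}$. The prefactor then equals $5/(4\ell^2)$, so the integrals of $\mathbb ES_r$ in (12) cancel. Since $\mathbb Em_r=m(u_0)$, we obtain
$$\mathbb ES_s\le e^{-s/\ell^2}S_0+20H^{-1/2}m(u_0).$$
Now use (10). ∎

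**Proposition 11.** *For every $N>0$ there is $C$ such that, for $L,\tau\ge1$ and $u_0=1_{[-L,L]}$,*

$$\mathbb P\Big(\sup_{s\ge\tau}m_s>\tau^{-N}\Big)\le CL\tau^{-a}.$$

*Proof.* Let $q=N+2a$, $\eta=2^{-q-1}/3$ and $\ell_j=2^j\ell_0$. By Lemma 10 and the Markov property, there are $T,C_1$ such that

$$\mathbb E\big[\Sigma_{\ell_j}(u(s+T\ell_j^2))\,\big|\,\mathcal F_s\big]\le\eta\,\Sigma_{\ell_j}(u(s))+C_12^{-aj}m_s, \tag{13}$$

where $\mathcal F_s$ is the noise filtration. Let $K\ge0$ be maximal with $3T\ell_K^2\le\tau$, so that $4^K\asymp\tau$. If there is no such $K$, the claim is trivial. We apply (13) first at increasing scales and then at decreasing scales. The two stages together take time at most $\tau$.

*Increasing scales.* Apply (13) successively with $j=0,\dots,K$. Let $x_j$ be the expectation of $\Sigma_{\ell_j}(u)$ after step $j$. Then $x_0\le CL$ and $x_j\le\eta x_{j-1}+2C_1L2^{-aj}$. Since $\eta\le2^{-a-1}$, we get $x_K\le CL2^{-aK}$.

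*Decreasing scales.* Let $X_0$ be the value of $\Sigma_{\ell_K}(u)$ at the end of the first stage. For $i=0,\dots,K-1$, run the equation for a further time $T\ell_{K-i}^2$, and let $X_{i+1}$ be the resulting value of $\Sigma_{\ell_{K-i-1}}(u)$. Since $m\le\Sigma_\ell^2$, (13) gives

$$\mathbb E[X_{i+1}\mid\text{past}]\le\sqrt2\,\big(\eta X_i+C_12^{-a(K-i)}X_i^2\big).$$

The right side is at most $3\eta X_i$ when $X_i\le d_i:=(\eta/C_1)2^{aK-qi}$. So the probability that $i$ is the first index with $X_i>d_i$ is at most
$$(3\eta)^ix_K/d_i\le C2^{-i}L4^{-aK}.$$

Summing over $i$, we find that outside an event of probability $CL\tau^{-a}$, the final mass is at most $d_K^2\le C\tau^{-N-a}$. By the maximal inequality, it then exceeds $\tau^{-N}$ later with conditional probability at most $C\tau^{-a}$. ∎

## 7. The threshold $5/6$

Throughout this section (H) holds and $b=0$.

### A lower bound for every $\sigma$

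Let $u_0$ be admissible and let $0\le f\le u_0$ with $0<m(f)<\infty$. With probability at least $1-C/t$,

$$u(t,x)\ge\frac{\delta}{2t}\cdot\frac{Z_f(t,x)}{\max(1,m(f))}. \tag{14}$$

To see this, compare $u$ with the solution started from $\delta f/(t\max(1,m(f)))$. Its mass stays below $\delta$ with probability at least $1-1/t$. Then apply (6) with $I_n=\mathbb R$ and $n_0=0$.

Under (I), take $f=u_01_{[x-t,x+t]}$. Since $\mathbb E(Z_{u_0}-Z_f)(t,x)\le2e^{-t/2}$, (3) shows that $Z_f(t,x)/Z_{u_0}(t,x)\to1$ in probability. Thus

$$\log u(t,x)\ge\log Z_{u_0}(t,x)-O_P(\log t). \tag{15}$$

### The upper bound

**Proposition 12.** *Let $\sigma$ be as in Section 6, $0\le u_0\le1$ and $x=0$. Suppose that*
$$t^{1/4}\le\tau\le t/2,\qquad\sqrt t\le B\le t,\qquad\Lambda:=B^2\tau/t\ge t^{1/3}.$$
*Let $n_0=\min\{n:t_n\ge\tau\}$. For large $t$,*

$$u(t,0)\le2M_{n_0}+4t^5e^{-t/24-\Lambda/4}$$

*outside an event of probability at most $C\big(B\tau^{-\theta}+e^{-c\Lambda t^{-1/3}}+t^{-1}\big)$.*

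*Proof.* We apply (6) with $I_n=[-B\sqrt{t_n},B\sqrt{t_n}]$. Put $\tau_j=2^j\tau$, and consider those $j\ge0$ with $\tau_j<t$.

*Step 1: the mass inside $I_n$.* Let $\bar u\ge u$ start from $1$. Let $u^j\le\bar u$ start from $1_{[-L_j,L_j]}$, where $L_j=2B\sqrt{\tau_{j+1}}$. For $t_n\in[\tau_j,\tau_{j+1})$, the Gaussian tail bound gives
$$\mathbb E\int_{I_n}(\bar u-u^j)(t_n,y)\,dy\le2L_je^{-B^2/2}.$$
Since $B^2\ge t$, all these integrals are at most $\delta/2$ with probability at least $1-C/t$.

Fix $N>8/\kappa$, so that $\tau^{-N}\le\delta/2$ for large $t$. Applying Proposition 11 to each $u^j$ gives

$$\mathbb P\Big(\max_{n_0\le n<J}\nu_n>\delta\Big)\le\frac Ct+C\sum_jL_j\tau_j^{-a}\le\frac Ct+CB\tau^{-\theta}.$$

*Step 2: the contribution from outside $I_n$.* Put $s_j=\min(\tau_{j+1},t)$ and $v_j=B\sqrt{\tau_j}/t$. Define

$$W_j^\pm=e^{-v_j^2(t-s_j)/2}\int e^{\pm v_jz}Z(s_j,z;t,0)\,dz,$$

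with $W_j^\pm=1$ if $s_j=t$. Completing the square and using the stationarity in (F2), we see that $W_j^\pm$ has the law of $Z_1(t-s_j,0)$.

Let $t_n\in[\tau_j,\tau_{j+1})$ with $n<J$, and let $\mathcal G_j$ be generated by the noise after time $s_j$. We have $\mathbb Eu(t_n,y)\le1$ and
$$1_{I_n^c}(y)\le e^{-v_jB\sqrt{\tau_j}}(e^{v_jy}+e^{-v_jy}).$$
Therefore

$$\mathbb E[\mathcal E_n|\mathcal G_j]\le e^{-v_jB\sqrt{\tau_j}+v_j^2t/2}(W_j^++W_j^-)=e^{-2^j\Lambda/2}(W_j^++W_j^-).$$

By (2), outside an event of probability $Ce^{-c\Lambda t^{-1/3}}$,
$$\log W_j^\pm\le-(t-s_j)/24+2^j\Lambda/6\qquad\text{for all }j.$$
Since $\tau\le\Lambda$, we have $s_j/24\le2^j\Lambda/12$. So outside that event, $\mathbb E[\mathcal E_n|\mathcal G_j]\le2e^{-t/24-\Lambda/4}$.

By Markov's inequality, $\mathcal E_n\le t^2\,\mathbb E[\mathcal E_n|\mathcal G_j]$ for all these $n$, with probability at least $1-2/t$. Hence $\mathcal E\le4t^3e^{-t/24-\Lambda/4}$, and (6) finishes the proof. ∎

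### Proof of Theorem 2(b)

The lower bound is (15). For the upper bound, translate so that $x=0$. Take $\tau=t^{1/3-\varepsilon}$ and $B=t^{1/2+\varepsilon}$, so that $\Lambda=t^{1/3+\varepsilon}$.

The condition $\gamma>5/6$ means $\theta>3/2$. Hence, for small $\varepsilon$,
$$B\tau^{-\theta}=t^{1/2-\theta/3+(1+\theta)\varepsilon}\to0.$$
By (3) and (I), the additive error in Proposition 12 is negligible compared with $M_0=Z_{u_0}(t,0)$. By (7), $\log M_{n_0}\le\log M_0+O_P(t^{1/3-\varepsilon})$. ∎

### Proof of Theorem 4

Put $\chi=2-2\gamma=1/(2\theta)$, so that $\chi\in[1/3,1)$. By (15) and (3), $U_t\ge-O_P(1)$. It remains to prove the two tail bounds.

*Upper bound.* Apply Proposition 12 with $B=\sqrt t$ and $\tau=\Lambda=rt^\chi$. The exceptional probability is at most $Cr^{-\theta}+C/t$.

Given the noise after $t_{n_0}$, the conditional mean of $M_{n_0}$ is at most $\int G_{n_0}$, which has the law of $Z_1(t-t_{n_0},0)$. By Markov's inequality and (2),
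$$\log M_{n_0}\le\log t-(t-\tau-1)/24+\tau/2$$
outside an event of probability $t^{-1}+Ce^{-cr}$. Thus $\limsup_t\mathbb P(U_t>r)\le Cr^{-\theta}$.

*Lower bound.* We begin with a second-moment estimate of the type found in [CX]. Since $\mathbb Eu=1$, Hölder's inequality gives $\mathbb Eu^{2\gamma}\le(\mathbb Eu^2)^{2\gamma-1}$. For $\tau\ge1$, let $V=\sup_{s\le\tau}\mathbb Eu(s,0)^2$. Itô's isometry gives $V\le1+C\sqrt\tau\,V^{2\gamma-1}$, and so $V\le C\tau^\theta$.

The variable $X=\int_{-L}^Lu(\tau,y)\,dy$ has mean $2L$, and

$$\operatorname{Var}X=\int_0^\tau\!\!\int(P_{\tau-s}1_{[-L,L]})^2\,\mathbb E\sigma(u)^2\,dy\,ds\le CL\tau V^{2\gamma-1}\le CL\tau^{\theta+1/2}.$$

Take $\tau=\rho t^\chi$ and $L=\sqrt{t\tau/48}$, with $\rho$ fixed. Cantelli's inequality gives

$$\mathbb P(X\ge L)\ge\frac{L^2}{L^2+\operatorname{Var}X}\ge\frac1{1+C\rho^\theta}.$$

On this event, restart the equation at time $\tau$, and apply (14) and (3) with $f=u(\tau)1_{[-L,L]}$. For large $t$ we have $m(f)\ge1$ and $P_{t-\tau}f(0)/m(f)\ge(2\pi t)^{-1/2}e^{-L^2/t}$. Hence there is $K$, independent of $\rho$, such that for large $t$, with conditional probability at least $1/2$,

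$$\log u(t,0)+\frac t{24}\ge\frac\tau{24}-\frac{L^2}t-Kt^{1/3}\ge\Big(\frac\rho{48}-K\Big)t^\chi.$$

Choosing $\rho=48(r+K+1)$ gives $\liminf_t\mathbb P(U_t>r)\ge cr^{-\theta}$. ∎

## 8. Proof of Corollary 3

The data in (ii) satisfy (I) at each fixed scaled point, because $\mathfrak f$ is locally bounded and $\sqrt T\ll T^{2/3}$. By Theorems 1 and 2, at finitely many points we may replace the nonlinear solutions by the linear ones, with an error $o_P(T^{1/3})$ in the logarithm. Part (ii) is then (F4).

In (i), $Z_{u_0}(t,x)/m(u_0)$ lies between the minimum and the maximum of $Z(0,y;t,x)$ over the support of $u_0$. This support shrinks to a point under the scaling, so the locally uniform convergence in (F4) applies. The same holds for the translated data, jointly.

Finally, by time reversal, $\int Z_{u_0}(T,x)\,dx$ has the law of $\int u_0(y)Z_1(T,y)\,dy$. The same minimum–maximum argument, with flat data in (F4), gives the GOE limit. ∎

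## 9. Proof of Theorem 5

By scaling and stationarity, take $\lambda=1$ and $x=0$. The case $k=1$ is trivial. Let $k>1$ and $\omega=(k^2-1)/24$.

For every $\varepsilon>0$, case (B) of Lemma 6 applies. By Minkowski's inequality, (F2) and (F3),
$$\Big\|\int G_n\Big\|_k\le\|\hat Z_{t-t_n}\|_k\le e^{\omega(t-t_n)+o(t)},$$
uniformly in $n$. So (5) and Jensen's inequality give, after renaming $\varepsilon$,

$$\|M_{n+1}-M_n\|_k\le\varepsilon\|M_n\|_k+C_\varepsilon e^{\omega(t-t_n)+o(t)}. \tag{16}$$

Iterating from $M_0=\int G_0$ and letting $\varepsilon\to0$ shows that $\limsup_t t^{-1}\log\|u(t,0)\|_k\le\omega$.

Call $k>1$ *good* if $\liminf_tt^{-1}\log\|u(t,0)\|_k>0$. We prove the theorem for good $k$, and then show that every $k>1$ is good.

*Step 1: the theorem holds for good $k$.* Let $X_s=\int_0^1u(s,y)\,dy$. By Lemma 6, Minkowski's inequality and stationarity,
$$\|u(s+1,0)\|_k\le C\|P_1u(s)(0)\|_k\le C\|X_s\|_k.$$
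So there is $c_2>0$ with $\|X_s\|_k\ge e^{c_2s}$ for large $s$.

Fix $\rho\in(0,1)$. Let $n_0=\lceil\rho J\rceil$, $s=t_{n_0}$ and $G=Z(s+2,\cdot\,;t,0)$. Average over the noise in $[s,s+2]$, and use $P_2u(s)\ge cX_sp_1$ and independence:

$$\|M_{n_0}\|_k\ge\|\langle P_2u(s),G\rangle\|_k\ge c\|X_s\|_k\,\|\langle p_1,G\rangle\|_k.$$

Minkowski's inequality, applied conditionally on $G$, gives $\|Z(s+1,0;t,0)\|_k\le C\|\langle p_1,G\rangle\|_k$. By (F3),
$$\|M_{n_0}\|_k\ge e^{c_2\rho t+\omega(1-\rho)t-o(t)}.$$
On the other hand, iterating (16) from $n_0$ gives

$$\|u(t,0)\|_k\ge(1-\varepsilon)^J\|M_{n_0}\|_k-C_\varepsilon e^{\omega(1-\rho)t+o(t)}.$$

Choose $\varepsilon$ with $-\log(1-\varepsilon)<c_2\rho/2$. The first term then dominates, so $\liminf_t t^{-1}\log\|u(t,0)\|_k\ge\omega(1-\rho)$. Let $\rho\to0$.

*Step 2: $k=2$ is good.* The hypotheses give $|\sigma(z)|\ge c(z-z_0)_+$ for some $z_0\in(0,1)$. Since $\|u\|_2\ge1$,
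$$\|\sigma(u)\|_2\ge c(\|u\|_2-z_0)\ge c(1-z_0)\|u\|_2.$$
Therefore $F(t)=\mathbb Eu(t,0)^2$ satisfies $F(t)\ge1+c\int_0^t(t-s)^{-1/2}F(s)\,ds$. Substituting this inequality into itself gives $F(t)\ge1+\pi c^2\int_0^tF(s)\,ds$. So $F$ grows exponentially.

*Step 3: every $k>1$ is good.* Since $L^k$ norms increase with $k$, the good exponents form a half-line. Suppose its infimum $k_*$ exceeds $1$. Write $\psi(k)=(k^3-k)/24$. For $1<k<k_*<k_1<k_2$, convexity of $k\mapsto\log\mathbb Eu^k$ and Step 1 give

$$\liminf_{t\to\infty}\frac1t\log\mathbb Eu(t,0)^k\ge\psi(k_1)-(k_1-k)\frac{\psi(k_2)-\psi(k_1)}{k_2-k_1}.$$

As $k,k_1\to k_*$ with $k_2$ fixed, the right side tends to $\psi(k_*)>0$. So some $k<k_*$ is good, which is a contradiction. ∎
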